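\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{exs}[thm]{Examples}
\renewcommand{\labelenumi}{(\roman{enumi})}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\haut}{ht}
\DeclareMathOperator{\rk}{rk}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\D}{\mathbb{D}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
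\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bX}{\mathbf{X}}

\begin{document}
\title{Polynomial maps of Banach-Colmez spaces and a non-linear fundamental lemma}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We extend the fundamental lemma of Colmez and Fontaine from linear maps to
polynomial maps, defined on arbitrary constructible subsets of Banach-Colmez
spaces. When the target is connected, either the image or its complement is
nowhere dense. When the target is $\mathbb C_p$, either the image or its
complement has finite Assouad dimension. No smoothness, properness or
transversality is assumed. We also determine the dimension and height of the
fibres of a polynomial map outside such an exceptional set. The proof uses a
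dimension theory for subfields of the function field of the Fargues-Fontaine
curve, built from the degrees of sheaves of K\"ahler differentials.
\end{abstract}

\section*{Introduction}

The proof by Colmez and Fontaine that weakly admissible filtered
$(\varphi,N)$-modules are admissible depends on a dichotomy, their
``fundamental lemma''~\cite[2.1]{CF}. Colmez~\cite{Col} sharpened it, and
Pl\^ut~\cite[Theorem 2.4.1]{Plut} proved the sharp form again by means of
spectral Banach spaces. It reads as follows. Let $E$ be an analytic extension
of $C=\mathbb C_p$ by a $\Qp$-vector space of dimension~$h$, and let
$f:E\to C$ be analytic and linear. Then either $\dim_{\Qp}f(E)\le h$, or $f$ is
onto and its kernel has dimension~$h$.

The linear theory is now well understood. Banach-Colmez spaces form an abelian
category with additive dimension and height~\cite{Col}, which
Le~Bras~\cite{LB} described by coherent sheaves on the Fargues-Fontaine
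curve~\cite{FF}. From this description, Du, Jiang and Liu~\cite{DJL} derived a
variant of the lemma for each Farey triangle. For non-linear equations, the
closest results are local and require a non-degenerate derivative. The
Jacobian criterion of Fargues and Scholze~\cite[IV.4]{FS} concerns spaces of
sections whose tangent bundle has positive slopes. Howe and Li~\cite{HL} show
that a transverse intersection of a $C$-analytic manifold with a perfectoid
Banach-Colmez space of complementary dimension is a $\Qp$-analytic manifold.

\bigbreak

We prove that the global dichotomy also holds without linearity. Let
$f:E\to E'$ be a polynomial map between Banach-Colmez spaces of any
dimensions, with $E'$ connected and non-zero. Let $M\subset E$ be defined by a
finite Boolean combination of polynomial equations. Then
(Theorem~\ref{thm:main}):
\begin{itemize}
\item \emph{exactly one of the sets $f(M)$ and $E'\setminus f(M)$ is nowhere dense;}
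\item \emph{if $E'$ has dimension one, for instance if $E'=C$, this set has
finite Assouad dimension.}
\end{itemize}
The Assouad dimension of a $\Qp$-vector subspace is its usual dimension, so
the second statement is the analogue of ``finite-dimensional or surjective''.
The first is an analogue of Chevalley's theorem on constructible images. For
$M=E$ we show that the critical values are small in the same two senses, which
gives the dimension and height of the other fibres. We also show that a
polynomial map $E\to C$ is onto unless it factors through $\pi_0(E)$
(Theorem~\ref{thm:fibres}). For linear $f$ this is the fundamental lemma. We
use the classification of vector bundles on the curve, so we do not obtain a
new proof of that case.

The dichotomy is false for general analytic maps and for disconnected targets.
The dimension of the exceptional set cannot be bounded in terms of $E$ and
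$E'$ (Examples~\ref{ex:sharp}). Our proof gives no explicit bound in terms of
the equations.

\bigbreak

The main difficulty is that the solutions of $f(x)=\lambda$ may escape to
infinity, or to the boundary of~$M$, as $\lambda$ moves. We control them by two
facts: the curve has no global K\"ahler differentials, and the resulting
dimension function cannot increase when solutions are rescaled and passed to a
limit. Several tools are borrowed from other subjects. The Wronskian estimate
and its use follow the algebraicity theorems for foliations of
Bost~\cite{Bost} and Bogomolov-McQuillan~\cite{BM}. The dimension function is
modelled on Hrushovski's predimensions~\cite{Hru}. Our form of Newton's method
is the usual argument behind Ekeland's variational principle.

The first part reduces polynomial maps to systems of equations in period
rings. The second part develops the dimension theory. The third part lifts and
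continues solutions, and ends with the proof of the main theorems.

\subsection*{Notations}

From now on $C$ is any complete algebraically closed extension of $\Qp$, and
$k=C^\flat$. An \emph{extension} of $k$ is always isometric, complete and
algebraically closed. The ring $B^+(k)$ of~\cite{FF} carries the
multiplicative Gauss norm $|\sum[a_n]p^n|=\max|a_n|p^{-n}$. We put
\[
P_m(k)=B^+(k)^{\varphi=p^m},\quad P(k)=\bigoplus_{m\ge0}P_m(k),\quad
U=P_1,\quad E_{1,h}=(B^+)^{\varphi^h=p}.
\]
The curve is $X_k=\Proj P(k)$, and $K(k)$ is its function field. A
\emph{prime} is a non-zero element of~$U$. We fix two linearly independent
primes $e_0,e_1\in U(k)$.

The map $T\mapsto\sum_{n\in\mathbb Z}p^{-n}[T^{p^{nh}}]$ is a homeomorphism
from the open unit disc of $k$ onto $E_{1,h}(k)=H^0(X_k,\cO(1/h))$
\cite{FF,Plut}. We write $T(x)$ for its inverse, so that
$|x|=\max_n p^n|T(x)|^{p^{nh}}$.

A subset $S$ of a Banach space has \emph{finite Assouad dimension} if, for
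some $n$, its intersection with every ball, of any radius $r$, is covered by
$n$ balls of radius $r/p$. Its closure is then locally compact and has finite
Hausdorff dimension.

\section{Polynomial maps and systems of equations}

\subsection{The curve and its ultrapowers}

Put $P=P(k)$, $Q=P_0=\Qp$ and $X=\Proj P$. We use the following results
of~\cite{FF}.
\begin{itemize}
\item[(C1)] $X$ is an integral Dedekind scheme, $H^0(\cO(m))=P_m$, and every
line bundle is some $\cO(m)$. For $m\ge1$, a non-zero element of $P_m$ is a
product of $m$ primes, unique up to order and $Q^\times$. The closed points
correspond to the lines of $P_1$ and have degree one. If $a,b\in P_m$ have no
common zero, then $aP_m+bP_m=P_{2m}$; hence $H^1(\cO)=0$.
\item[(C2)] A vector bundle is globally generated if and only if its slopes
are $\ge0$. It has no non-zero section if and only if its slopes are $<0$.
Slopes add in tensor products.
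\end{itemize}
Moreover, every bundle on $X_k$ is a sum of stable bundles $\cO(\alpha)$,
$\alpha\in\mathbb Q$, and these are compatible with extension of~$k$. The
sections of a bundle form a Banach space, which is finite-dimensional if and
only if the slopes are $\le0$. Maps of bundles induce morphisms of
Banach-Colmez spaces, and these have closed image~\cite{Col,LB}.

We call a torsion-free quasi-coherent sheaf \emph{spanned} if its global
sections generate its generic fibre. It then contains a free subsheaf with
torsion quotient, so its $H^1$ vanishes. Consequently, extensions of spanned
sheaves are spanned. A torsion-free sheaf of finite rank without non-zero
sections is coherent, because the degrees of its coherent subsheaves are
bounded above.

Let $\cU$ be an ultrafilter. ``For most $i$'' means ``for all $i$ in a member
of $\cU$''. For a Banach space $V$, let $V^*$ be the space of bounded families
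modulo those whose norm tends to zero along~$\cU$. The class of $x=(x_i)$ is
its \emph{limit}~$\bar x$. The field $k^*$ is an extension of~$k$.

\begin{lem}\label{lem:ultra}
For every vector bundle $\cE$ on $X_k$, we have
$H^0(X_k,\cE)^*=H^0(X_{k^*},\cE)$. This is compatible with products, Gauss
norms and the coordinates~$T$.
\end{lem}

\begin{proof}
Witt vectors commute with products. This gives a ring map
$(\prod W(\cO_k))[1/p]\to W(\cO_{k^*})[1/p]$, and the image of $(x_i)$ has norm
$\lim|x_i|$. The map extends to uniform limits of such families. These include
the constant families in $B^+$, and the bounded families in $E_{1,h}$, on which
the map commutes with $T$ and~$\varphi$. A bounded family in $P_m$ is a product
of bounded families in~$U$. We thus get an isometry $P_m(k)^*\to P_m(k^*)$,
which is onto by~(C1). Every bundle is the kernel of a map
$\cO(m)^r\to\cO(m')^{r'}$, and ultrapowers preserve kernels of maps with closed
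image. Finally, a map $\cO(1/h)\to\cO(m)$ has the form
$x\mapsto\sum a_j\varphi^j(x)$ with $a_j\in B^+$, so the two identifications
obtained for $E_{1,h}$ agree.
\end{proof}

We also use ultrapowers $S^\cU$ of sets, always for one fixed non-principal
ultrafilter on~$\mathbb N$. Put $\bP=\bP(k)=\bigoplus_m P_m(k)^\cU$,
$\bQ=\Qp^\cU$ and $\bX=\Proj\bP$, with function field $\bK=\bK(k)$.

\emph{The ring $\bP$ satisfies \textup{(C1)} and \textup{(C2)}, with
$Q=\bQ$.} Indeed, factorization and the B\'ezout property pass to $\bP$ by
\L o\'s's theorem, and they imply the rest of~(C1). A bundle on $\bX$ is the
kernel of a matrix over~$\bP$. It is therefore represented by a sequence of
bundles on $X_k$ of the same rank and degree, and its sections are the classes
of sequences of sections. Conversely, a sequence of subbundles of $\cO(m)^r$ of
bounded degree has Pl\"ucker coordinates of bounded degree, so it defines a
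subbundle on~$\bX$. Thus Harder-Narasimhan filtrations correspond, and (C2)
follows.

\subsection{Systems of equations}

Fix $d\ge0$ and $\cF=\bigoplus_{j=1}^d\cO(1/h_j)$, and put $F=H^0(\cF)$.
By~(C2), we may embed each summand of $\cF$ as a subbundle of some $\cO(1)^n$.
Thus a point $\lambda=(\lambda_1,\dots,\lambda_d)$ of $F$ has coordinates
in~$U$.

A \emph{system} is a finite set of homogeneous polynomial equations over $P(k)$
in unknowns $t\in U^N$ and $\lambda\in F$. Let $\D^n$ be the Berkovich open unit
polydisc over~$k$. Through the coordinates $T$, a point $(t,\lambda)$ over an
extension of $k$ defines a point of $\D^{N+d}$, its \emph{type}. Two points have
the same type if and only if they become equal in a common extension. The
types of $k$-points are called \emph{classical}; they are dense. Coordinate
projections between polydiscs are open~\cite[3.7.4]{Ber93}.

By Lemma~\ref{lem:ultra}, the type of the limit of a bounded family is the
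limit of the types. Hence $|g|$ is continuous on $\D^{N+d}$ for every
homogeneous polynomial~$g$. If $g$ has degree one, $T\circ g$ induces a
continuous map to~$\D$. In particular, the types of the solutions of a system
form a closed set.

\begin{df}
A \emph{basic set} $Z\subset\D^{N+d}$ is the set of types of those solutions of
a system that satisfy a given homogeneous inequation $g\ne0$. We write $\cA$
for its image in~$\D^d$. For an extension $k'$, we write $A(k')\subset F(k')$
for the projection of the set of such solutions over~$k'$.
\end{df}

\subsection{Polynomial maps}

We regard Banach-Colmez spaces as sheaves of $\Qp$-vector spaces on perfectoid
spaces over~$C$, as in~\cite{LB}. Topological statements refer to their Banach
spaces of $C$-points. We write $\pi_0(E)$ for the largest quotient of $E$ of
finite dimension over $\Qp$, and $E^0$ for the kernel of $E\to\pi_0(E)$. The
space $E$ is \emph{connected} if $E=E^0$.

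\begin{df}
A map $E\to E'$ is \emph{polynomial} if it is a finite sum of maps
$x\mapsto b(x,\dots,x)$, where $b:E^n\to E'$ is a multilinear morphism of
sheaves and $n\ge0$. A subset of $E$ is \emph{constructible} if it is a finite
Boolean combination of zero sets of polynomial maps from $E$ to Banach-Colmez
spaces.
\end{df}

For example, any polynomial over $C$ in the functions $\theta\circ\varphi^j$ is
a polynomial map $E_{1,h}\to C$, where $\theta:B^+\to C$ is Fontaine's map. The
products $P_m\times P_n\to P_{m+n}$ are also polynomial.

\begin{lem}\label{lem:cover}
A Banach-Colmez space of dimension $d$ is the quotient of a space
$\Qp^r\times\prod_{j=1}^dE_{1,h_j}$ by a finite-dimensional $\Qp$-subspace. If
it is connected, we may take $r=0$.
\end{lem}

\begin{proof}
The space is the quotient, by a finite-dimensional subspace, of an extension
$Y$ of $C^d$ by a finite-dimensional space. Let $Y_j\subset Y$ be the inverse
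image of the $j$-th axis. Then $\prod Y_j\to Y$ is onto with finite-dimensional
kernel. Each $Y_j$ is the sum of a finite-dimensional space and of either $C$
or some $E_{1,h}$ (\cite[\S2.3]{Plut}, see also~\cite[\S3]{DJL}), and
$C\simeq U/\Qp$. In the connected case, the cokernel of $\prod E_{1,h_j}$ is
finite-dimensional, hence zero.
\end{proof}

\begin{prop}\label{prop:reduce}
Let $f:E\to E'$ be polynomial, let $M\subset E$ be constructible, and let
$F\to E'$ be onto with finite-dimensional kernel. Then the inverse image of
$f(M)$ in $F$ is a finite union of sets $A(k)$ attached to basic sets. The same
basic sets serve over every extension of~$k$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:cover} we may assume $E=H^0(\cE)$ with $\cE$ spanned. Let
$g:E\to G$ be polynomial. Write $G=H^0(\cG)/V$, with $\cG$ spanned and $V$
finite-dimensional.

Ansch\"utz and Le~Bras~\cite[\S3]{AL} prove that derived global sections embed
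perfect complexes on the relative curve fully faithfully into the derived
category of v-sheaves of $\Qp$-vector spaces, over any perfectoid base. This
functor therefore preserves internal $\mathrm{RHom}$, and $G$ lies in its
image~\cite{LB}. By adjunction, a multilinear morphism $E^n\to G$ factors
through a linear morphism $H^0(\cE^{\otimes n})\to G$. So $g=\gamma\circ\nu$,
where $\gamma$ is linear and $\nu(x)=(x^{\otimes n})_{n\le D}$ is a section of
$\cH=\bigoplus_{n\le D}\cE^{\otimes n}$.

Choose a surjection from some $H^0(\cK)$, with $\cK$ spanned, onto
$H^0(\cH)\times_GH^0(\cG)$. Its components come from maps of bundles
$\alpha,\alpha'$. A section $u$ of $\cG$ represents $g(x)$ if and only if there
is $\kappa\in H^0(\cK)$ with
\begin{equation}\label{eq:graph}
\alpha(\kappa)=\nu(x),\qquad\alpha'(\kappa)=u.
\end{equation}
This expresses the graph of $f$ and the conditions $g(x)=0$.

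The condition $g(x)\ne0$ means that $u$ and a basis of $V$ are linearly
independent over~$\Qp$. Now $n$ sections of $\cG$ are independent if and only
if the kernel of the corresponding map $v:\cO^n\to\cG$ has negative slopes. The
degree of this kernel is at least $-\deg\cG$, so it is isomorphic to one of
finitely many bundles~$\cK_0$. It is isomorphic to $\cK_0$ if and only if some
minor of $v$ of size $n-\rk\cK_0$ is non-zero, and there is a map
$\beta:\cK_0\to\cO^n$ with $v\beta=0$ whose maximal minors have no common zero.
These minors $\beta_I$ lie in $P_e$, where $e=-\deg\cK_0$. They have no common
zero if and only if $e_0^{2e}$ and $e_1^{2e}$ belong to $\sum\beta_IP_e$: apply
(C1) to two general $\Qp$-linear combinations of them.

It remains to embed each bundle in some $\cO(m)^r$ with $m\ge1$, to clear
denominators, and to replace each unknown in $P_m$ by a product of $m$ unknowns
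in~$U$. Several inequations may be replaced by their product.
\end{proof}

\section{Differential forms on the curve}

In this part $P$ denotes either $P(k)$ or $\bP(k)$, with field of constants
$Q$, curve $X$ and function field~$K$. All subfields of $K$ are assumed to
contain~$Q$. We first prove an estimate for Wronskians. We deduce from it a
closure operation on subfields, and then a dimension function that behaves well
under limits.

\subsection{Wronskians}

\begin{lem}\label{lem:flat}
Let $V\subset V'$ be a local inclusion of valuation rings containing
$\mathbb Q$. Then $\Omega_{V'/V}$ is torsion-free in each of the following
cases:
\begin{enumerate}
\item $V'$ is a discrete valuation ring, and $V$ is a field or contains a
uniformizer of~$V'$;
\item the value group of $V$ is divisible.
\end{enumerate}
\end{lem}

\begin{proof}
In case (i) the map is regular, hence a filtered colimit of smooth maps
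\cite[Tag 07GC]{Stacks}. In case (ii) we may pass to strict henselizations.
The fraction field of $V$ is then algebraically closed, and the statement is
\cite[Theorem 6.5.20]{GR}.
\end{proof}

For a subfield $L$, let $\Omega_L$ be the image of the sheaf of algebraic
K\"ahler differentials $\Omega_{X/Q}$ in the constant sheaf $\Omega_{K/L}$. It
is torsion-free, hence flat, and $\Omega_Q=\Omega_{X/Q}$ by
Lemma~\ref{lem:flat}. For $L\subset R$, put
\[
\cW_{R/L}=\ker(\Omega_L\to\Omega_R).
\]
This is the saturated subsheaf with generic fibre $K\otimes_R\Omega_{R/L}$.

\begin{lem}\label{lem:wronski}
Let $R$ be a subfield. Let $\mathfrak D$ be an $R$-vector space of
$Q$-derivations of $R$, of dimension $r$ and stable under brackets, with field
of constants~$L$. Let $\cQ$ be a bundle with negative slopes and generic fibre
$\Hom_R(\mathfrak D,K)$. Assume that $\dd a\in\cQ_y$ for all closed points $y$
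and all $a\in R\cap\cO_y$.

If $f_1,\dots,f_\rho\in R$ are linearly independent over $L$, and their poles
are bounded by an effective divisor of degree $H$, then $\rho\le2(2rH+1)^r$.
\end{lem}

\begin{proof}
We may assume $r\ge1$. Choose $u_1,\dots,u_r\in R$ whose differentials form a
basis of~$\mathfrak D^\vee$. The dual derivations $\partial_j$ commute, and
define a Taylor expansion $\tau:R\to R[[z_1,\dots,z_r]]$. A change of $u$
changes $\tau$ by a substitution in~$z$, so the $j$-th graded piece of the
target is canonically $\Sym^j\mathfrak D^\vee$. The $\tau(f_a)$ are independent
over~$R$: applying the $\partial_j$ to a shortest relation with one coefficient
equal to~$1$ shows that all its coefficients lie in~$L$.

Let $V$ be the span of the $\tau(f_a)$. Let $\mathcal V_j\subset\Sym^j\cQ$ be
the subbundle defined by $\mathrm{gr}^jV$, of rank~$r_j$. Then
$w=\tau(f_1)\wedge\dots\wedge\tau(f_\rho)$ is a non-zero rational section of
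$\bigotimes_j\det\mathcal V_j$. The slopes of $\cQ$ are at most $-1/r$, so this
line bundle has degree at most $-\sum jr_j/r$.

Fix $y$ and put $R_y=R\cap\cO_y$. The $R_y$-module generated by $\dd R_y$ in
$\mathfrak D^\vee$ lies in $\cQ_y$, so it is free of rank~$r$. We may choose
$u_j\in R_y$ whose differentials form a basis of it. Then the $\partial_j$
preserve~$R_y$. The coordinates of $w$ are minors of the matrix of Taylor
coefficients, so $w$ is regular at $y$ if the $f_a$ are. Multiplying all $f_a$
by $c\in R^\times$ multiplies $w$ by $c^\rho$. Taking for $c$ the inverse of
the $f_a$ with the worst pole at $y$, we see that $w$ has at most $\rho H$
poles in all.

Hence $\sum jr_j\le r\rho H$, and
$\rho/2\le\sum_{j\le2rH}r_j\le(2rH+1)^r$.
\end{proof}

\subsection{Closed subfields}

\begin{prop}\label{prop:alg}
Every finite set of global sections of $\Omega_L$ lies in a spanned sheaf
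$\cW_{R/L}$ with $R$ finitely generated over~$L$.
\end{prop}

\begin{proof}
We omit $L$ from the notation. For $R$ finitely generated, let
$\cS_R\subset\cW_R$ be the saturation of the subsheaf generated by global
sections, and let $\cQ_R=\cW_R/\cS_R$. As $H^1(\cS_R)=0$, the sheaf $\cQ_R$ has
no non-zero section. So it is a bundle with negative slopes. Among the fields
$R$ such that $\cW_R$ contains the given sections, choose one with $\deg\cQ_R$
maximal.

\emph{Step (i): enlarging $R$ without changing $\cQ_R$.} For a suitably ordered
transcendence basis $(x_a)$ of $R$, the generic fibre of $\cS_R$ has a basis
\[
\eta_a=\dd x_a+\sum_{b>s}c_{ab}\,\dd x_b\qquad(1\le a\le s).
\]
Its field of definition is $R_1=R(c_{ab})$. Let $\omega=\sum f_a\eta_a$ be a
global section of~$\cS_R$. The global section $\dd\omega$ of
$\bigwedge^2\Omega_L$ lies in the saturated subsheaf $\Omega_L\wedge\cW_R$. Its
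image in $\Omega_R\otimes\cQ_R$ is $\sum f_a\,\dd c_{ab}\otimes\dd x_b$.
Letting $\omega$ run through a generic basis, we obtain a generically
surjective map $(\cQ_R^\vee)^s\to\cW_{R_1}/\cW_R$.

Its source has positive slopes. So the cokernel of $\cQ_R\to\cQ_{R_1}$ has
positive degree unless it is zero. The kernel has negative degree unless it is
zero. By maximality, both vanish. Iterating, we obtain fields
$R\subset R_1\subset R_2\subset\cdots$ with the same bundle~$\cQ$, of rank $r$
say. Put $R_\infty=\bigcup R_i$ and $\cS=\bigcup\cS_{R_i}$.

\emph{Step (ii): the foliation.} The generic fibre of $\cS$ is defined over
$R_\infty$. Let $\mathfrak D$ be the $r$-dimensional space of $L$-derivations
of $R_\infty$ that annihilate it. For a global section $\omega$ of $\cS$, the
formula for $\eta_a$ shows that the image of $\dd\omega$ in
$\bigwedge^2(\Omega_L/\cS)$ lies in the saturated subsheaf $\bigwedge^2\cQ$.
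This has negative slopes, so the image is zero. Thus $\mathfrak D$ is stable
under brackets. Let $L_\infty$ be its field of constants.

If $r+1$ elements of $R_\infty$ were algebraically independent over $L_\infty$,
their monomials of degree at most $D$ would contradict Lemma~\ref{lem:wronski}
for large~$D$. Choose $u_1,\dots,u_r\in R$ whose differentials are independent
in~$\cQ$. They are algebraically independent over $L_\infty$, so $R$ is
algebraic over $L_\infty(u)$. It is therefore algebraic over $L'(u)$ for some
$L'\subset L_\infty$ finitely generated over~$L$.

\emph{Step (iii): the iteration stops.} Put $R'=RL'$. By counting ranks, the
kernel of $\cW_{R'}\to\cQ$ is $\cW_{L'}$. If $R_i\subset R'$, then
$\cS_{R_i}=\cW_{R_i}\cap\cW_{L'}$ is defined over $R'$, so $R_{i+1}\subset R'$.
Hence $R_\infty=R'$ is finitely generated, and equals some~$R_i$. Then
$\cW_{L'}=\cS_{R_i}$ is spanned and contains the given sections.
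\end{proof}

\begin{df}
A subfield $L$ is \emph{closed} if it is algebraically closed in $K$ and
$H^0(\Omega_L)=0$. The \emph{closure} $\cl(L)$ of any subfield $L$ is the union
of the finitely generated extensions $R$ of $L$ such that $\cW_{R/L}$ is
spanned.
\end{df}

This union is directed. By Proposition~\ref{prop:alg} and the vanishing of
$H^1(\cW_{\cl(L)/L})$, it is the smallest closed subfield containing~$L$.

The \emph{prime factors} of $a\in K^\times$ are the primes at its zeros and
poles. For a finite non-empty family $t$ of primes, let $L_t=L(t_j/t_l)_{j,l}$.
Let $\cW_t\subset\Omega_L$ be the coherent subsheaf generated at each $y$ by the
$\dd(t_j/t_l)$ with $t_l(y)\ne0$.

\begin{lem}\label{lem:primes}
Let $L\subset R$ be subfields.
\begin{enumerate}
\item If $t$ consists of the prime factors of finitely many elements of
$R^\times$, then the forms $\dd\log(t_j/t_l)$ are global sections of the image
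of $\cW_t$ in~$\Omega_R$.
\item Suppose that $R\ne Q$ is finitely generated over $L$ and that $\cW_{R/L}$
is spanned. Then there is a family $t$ with $R\subset L_t$ and $\cW_t$ spanned.
It can be chosen to contain the prime factors of finitely many given elements
of~$R^\times$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Fix $y$, and $l$ with $t_l(y)\ne0$. The form $\dd\log(t_j/t_l)$ lies in
$\cW_t$ at $y$ unless $t_j(y)=0$. In that case, one of the given elements $a$
has order $e\ne0$ at~$y$. The relation $\dd\log a=0$ in $\Omega_R$ expresses
$e\,\dd\log(t_j/t_l)$ through forms of the first kind.

(ii) Start with the prime factors of a finite set of generators of~$R$. Then
adjoin, finitely many times, the prime factors of finitely many elements of the
current field~$L_t$. The families so obtained form a directed set. By (i) and
induction, the image of each $\cW_t$ in $\Omega_R$ is spanned.

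Let $R^+$ be the union of the $L_t$. We claim that the union of the $\cW_t$ is
$\cW_{R^+/L}$. At a point $y$, the ring $V=R^+\cap\cO_y$ is a field or contains
a uniformizer. By Lemma~\ref{lem:flat}, the stalk of $\cW_{R^+/L}$ is therefore
generated by the $\dd a$ with $a\in V$. Such a form lies in $\cW_t$ at $y$ once
$t$ contains the prime factors of~$a$. This proves the claim.

Hence some $\cW_t$ contains global sections that generate $\cW_{R/L}$
generically. It is then an extension of two spanned sheaves.
\end{proof}

\begin{thm}\label{thm:closed}
For every extension $k'$ of $k$, the fields $\Qp$ and $K(k)$ are closed
in~$K(k')$.
\end{thm}

\begin{proof}
Let $(L,k_0)$ be $(\Qp,\overline{\mathbb F}_p)$ or $(K(k),k)$. A valuation that
is trivial on $L$ is trivial on its algebraic extensions. So a non-zero element
algebraic over $L$ has no prime factors in the first case, and only prime
factors from $U(k)$ in the second. It thus belongs to~$L$.

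Suppose that $H^0(\Omega_L)\ne0$. Proposition~\ref{prop:alg} and
Lemma~\ref{lem:primes} give $t\in U(k')^N$ with $\cW_t$ spanned and non-zero.
In particular some $T(t_j)$ is not in~$k_0$.

The tensor norm on $k'\widehat\otimes_{k_0}k'$ is multiplicative, because $k_0$
is algebraically closed~\cite{BY}. So this ring has no non-trivial idempotent,
and its Berkovich spectrum is connected~\cite[\S7.4]{Ber90}. Each point of the
spectrum gives a $k_0$-embedding $\sigma$ of $k'$ into an extension $k''$
of~$k'$. We may use the same $k''$ for all points. The function
$|\sigma(t)-t|$ is continuous on the spectrum. It vanishes at the diagonal
point and not at the tensor norm. It thus takes all values in some interval
$[0,c]$ with $c>0$.

Given $0<a\le c$, choose $\sigma_i$ with $|\sigma_i(t)-t|=ap^{-i}$. The limit
$v\in U(k''^*)^N$ of $p^{-i}(\sigma_i(t)-t)$ has norm~$a$. Each $\sigma_i(t)$
satisfies the homogeneous relations of $t$ over~$L$, so $v$ satisfies their
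linearizations at~$t$. A solution of these linear equations defines an
$L$-derivation on $L_t$, which is a section of the pull-back of $\cW_t^\vee$.
This section vanishes only if the solution is in $\Qp t$. As $\cW_t^\vee$ has
slopes $\le0$, the solutions form a finite-dimensional $\Qp$-vector space. A
non-archimedean norm on such a space takes only countably many values, a
contradiction.
\end{proof}

For $x\in P_m$ we write $x\in L$ for $x/e_0^m\in L$, and $L(x)$ for
$L(x/e_0^m)$. We do the same for tuples.

\begin{cor}\label{cor:sep}
If $R\subset K(k)$ has finite transcendence degree over $\Qp$, then
$\{u\in U(k):u\in\cl(R)\}$ is a separable metric space.
\end{cor}

\begin{proof}
Consider the coordinates $T$ of $e_0$ and of the prime factors of a
transcendence basis of~$R$. They lie in a complete algebraically closed
subfield $k_2\subset k$ with a countable dense subset. By
Theorem~\ref{thm:closed}, our set is contained in $U(k_2)$.
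\end{proof}

A \emph{base} is a subfield containing $e_1$ and the coefficients of the linear
equations defining~$\cF$. Over a base $L$, each $x\in P_m$ gives a global
section $\dd x=e_0^m\dd(x/e_0^m)=e_1^m\dd(x/e_1^m)$ of $\Omega_L(m)$. Each
section $\lambda$ of $\cF$ gives a map $\dd\lambda:\cF^\vee\to\Omega_L$. We say
that $\lambda$ is \emph{generic} over $L$ if
\[
\lambda_j\notin\cl(L(\lambda_1,\dots,\lambda_{j-1}))\qquad(1\le j\le d).
\]
By Theorem~\ref{thm:closed}, a point of $F(k')$ is generic over $K(k)$ if its
type is the Gauss point of a closed polydisc with positive radii. When $d=1$,
it suffices that the type be non-classical.

\begin{lem}\label{lem:generic}
If $\lambda$ is generic over a closed base $L$, then $\dd\lambda$ is injective.
Every coherent subsheaf of its cokernel is a bundle with slopes $\le0$.
\end{lem}

\begin{proof}
We claim that a coherent $\cW\subset\Omega_L$ containing the image of
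$\dd\lambda$ has degree at most~$-d$. This is clear for $d=0$. In general, the
image of $\cW$ in $\Omega_{\cl(L(\lambda_1))}$ has degree at most $1-d$ by
induction. The kernel is non-zero, since $\dd\lambda_1\ne0$, so it has degree
at most~$-1$.

Now $\cF^\vee$ has degree $-d$ and negative slopes. The claim shows that the
kernel of $\dd\lambda$ has degree $\ge0$, so it is zero. It also shows that no
coherent subsheaf of the cokernel has positive degree.
\end{proof}

\subsection{Dimension and specialization}

All fields $R$ in this subsection have finite transcendence degree over~$Q$. We
put $\delta(R)=-\deg\cW_{R/Q}$. For $P=P(k)$, this is a non-negative integer by
Theorem~\ref{thm:closed}.

Let $\bP^\circ$, $\bQ^\circ$ and $\bK^\circ$ be the rings of elements of bounded
norm. By Lemma~\ref{lem:ultra}, $\bK^\circ$ is a valuation ring with residue
field $K(k^*)$. The valuation ring $\bQ^\circ$ has residue field $\Qp$ and
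divisible value group $\mathbb Z^\cU/\mathbb Z$. For $R\subset\bK$, let
$\bar R\subset K(k^*)$ be the residue field of~$R$.

\begin{prop}\label{prop:special}
For $R\subset\bK$, the sheaf $\cW_{R/\bQ}$ is coherent and
$\delta(\bar R)\le\delta(R)$.
\end{prop}

\begin{proof}
\emph{Step (i): the transcendence degrees agree.} Let $x_1/x_0,\dots,x_n/x_0$
be a transcendence basis of $R$, with $x_j\in\bP_m$. The transcendence degree
$r$ of $\bar R$ over $\Qp$ is at most~$n$. The forms of degree $D$ in the $x_j$
span a $\bQ$-subspace of $\bP_{Dm}$ of dimension $\rho=\binom{D+n}{n}$. It is
represented by $\rho$-dimensional subspaces of $P_{Dm}(k)$. Choose in each an
orthogonal basis over $\Qp$, with norms in $[1,p)$. The limits are linearly
independent in $P_{Dm}(k^*)$, and their ratios lie in~$\bar R$.

Apply Lemma~\ref{lem:wronski} to all $\Qp$-derivations of $\bar R$, with
$\cQ=\cW_{\bar R/\Qp}$. This is allowed by Theorem~\ref{thm:closed}, and gives
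$\binom{D+n}{n}\le2(2rDm+1)^r$ for all~$D$. So $r=n$. Choose
$u_1,\dots,u_n\in R\cap\bK^\circ$ with algebraically independent residues.

Now take any coherent subsheaf of $\cW_{R/\bQ}$ of rank $n$, and let $-e$ be its
degree. It gives a non-zero global section
\[
\eta=c\,\dd u_1\wedge\dots\wedge\dd u_n
\]
of $(\bigwedge^n\Omega_\bQ)(e)$, where $c$ is a homogeneous fraction of
degree~$e$. After scaling by $\bQ^\times$, the limit $\bar c$ exists and is
non-zero. We show that the non-zero form
$\bar\eta=\bar c\,\dd\bar u_1\wedge\dots\wedge\dd\bar u_n$ is regular at every
closed point $y$ of $X_{k^*}$. This gives $e\ge\delta(\bar R)$, which proves
both assertions.

\emph{Step (ii): the local ring at $y$.} Say $e_0(y)\ne0$, and use $e_0$ to
trivialize $\cO(1)$. Consider the local ring
\[
O=\{a/b:\ a,b\in\bP_m^\circ\text{ for some }m,\ \bar b(y)\ne0\}.
\]
Call \emph{parameter} an element $\pi=t/e_0$, where $t\in\bP_1^\circ$ and
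$\bar t$ is a prime vanishing at~$y$. By factorization, $\bK^\circ$ is obtained
from $O$ by inverting all parameters. The ring $O\otimes_{\bQ^\circ}\bQ$ is a
localization of the affine ring $\bP[1/e_0]_0$ of~$\bX$.

For each parameter, $O/\pi$ is a valuation ring dominating $\bQ^\circ$. Indeed,
no non-zero element of $\bQ^\circ$ lies in $\pi O$. Let $a\in\bP_m^\circ$ be
not divisible by~$t$. Choose $b_i\in P_{m-1}(k)$ such that $|a_i-t_ib_i|$ is at
most twice the distance from $a_i$ to the closed subspace $t_iP_{m-1}(k)$. Then
$a-tb=\varepsilon a'$, with $\varepsilon\in\bQ^\circ$ and
$a'\in\bP_m^\circ$, and $\bar a'$ is not divisible by~$\bar t$. Thus every
non-zero element of $O/\pi$ is a unit times an element of~$\bQ^\circ$.

Consider the conormal sequence
\[
O/\pi\xrightarrow{\ \dd\pi\ }\Omega_{O/\bQ^\circ}/\pi\longrightarrow
\Omega_{(O/\pi)/\bQ^\circ}\longrightarrow0.
\]
The first map is injective. Indeed, after tensoring with $\bQ$ it is the
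conormal map at a closed point of~$\bX$, in characteristic zero. The last term
is torsion-free by Lemma~\ref{lem:flat}(ii). So the middle term is flat over
$O/\pi$. Put $\Lambda=\bigwedge^n\Omega_{O/\bQ^\circ}$. Then
$\Lambda/\pi\Lambda$ has no $\bQ^\circ$-torsion. By Lemma~\ref{lem:flat}, both
$\Lambda\otimes_{\bQ^\circ}\bQ$ and $\Lambda\otimes_O\bK^\circ$ embed in
$\bigwedge^n\Omega_{\bK/\bQ}$. Let $\Lambda'$ be the image of $\Lambda$ there.

\emph{Step (iii): regularity.} Since $\eta$ is regular on $\bX$, we have
$\varepsilon\eta\in\Lambda'$ for some non-zero $\varepsilon\in\bQ^\circ$. Since
$c$ and the $u_j$ lie in $\bK^\circ$, we have $\pi_1\cdots\pi_s\eta\in\Lambda'$
for some parameters~$\pi_j$.

Let $\xi$ be any form such that $\varepsilon\xi$ and $\pi\xi$ are the images of
elements $\alpha,\beta\in\Lambda$. Then $\pi\alpha-\varepsilon\beta$ is killed
by a non-zero element of $\bQ^\circ$. Hence $\beta\in\pi\Lambda$, and
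$\xi\in\Lambda'$. Removing the $\pi_j$ one at a time in this way, we get
$\eta\in\Lambda'$. The residue map sends $O$ to $\cO_y$, so $\bar\eta$ is
regular at~$y$.
\end{proof}

Thus $\delta\ge0$ for both kinds of curves, and we may define
\[
\Delta(R)=\min_{R'\supset R}\delta(R').
\]
This function is increasing in $R$. Proposition~\ref{prop:special} gives
$\Delta(\bar R)\le\Delta(R)$.

\begin{lem}\label{lem:Delta}
\begin{enumerate}
\item Every field attaining the minimum $\Delta(R)$ lies in $\cl(R)$.
\item For $R\subset R'$, we have $\Delta(R')=\Delta(R)$ if and only if
$R'\subset\cl(R)$.
\item If $R$ is a base and $\lambda$ a section of $\cF$, then
$\Delta(R(\lambda))\le\Delta(R)+d$. Equality holds if and only if $\lambda$ is
generic over~$R$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $R_1$ attain the minimum. If $R_1\not\subset\cl(R)$, the image of
$\cW_{R_1/Q}$ in $\Omega_{\cl(R)}$ has negative degree. The kernel $\cW$ then
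has degree greater than $-\delta(R_1)$. It lies between $\cW_{R/Q}$ and some
$\cW_{R_2/Q}$ with $\cW_{R_2/R}$ spanned. So
$\delta(R_2)\le-\deg\cW<\delta(R_1)$, a contradiction. This proves~(i), and the
direct implication in~(ii).

If $R'\subset\cl(R)$, then $R_1R'$ lies in some $R_2$ of finite transcendence
degree with $\cW_{R_2/R}$ spanned. Its quotient $\cW_{R_2/R_1}$ has degree
$\ge0$, so $\delta(R_2)\le\delta(R_1)$. This completes~(ii).

Finally, $\cW_{R_1(\lambda_j)/R_1}$ receives a generically surjective map from
$\cO(-1/h_j)$, so its degree is at least~$-1$. Adjoining one $\lambda_j$ thus
raises $\Delta$ by at most one, and (iii) follows from~(ii).
\end{proof}

\begin{cor}\label{cor:defect}
For every $R_0\subset\bK(k)$, there are an extension $k_1$ of $k$ and a field
$R_1$, with $R_0\subset R_1\subset\bK(k_1)$, having the following property. For
every extension $k'$ of $k_1$ and every $R$ with $R_1\subset R\subset\bK(k')$,
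\[
\Delta(\bar R)-\Delta(\bar R_1)\le\Delta(R)-\Delta(R_1),
\]
where $\Delta$ is computed in $K(k'^*)$ on the left and in $\bK(k')$ on the
right.
\end{cor}

\begin{proof}
Choose $k_1$ and $R_1\supset R_0$ that minimize the non-negative integer
$\Delta(R_1)-\Delta(\bar R_1)$. It suffices to see that this integer does not
increase when $k_1$ is replaced by~$k'$. Pulling back a sheaf of differentials
and saturating it cannot lower its degree, so $\Delta(R_1)$ does not increase.

The number $\Delta(\bar R_1)$ is unchanged. Indeed, by
Lemma~\ref{lem:Delta}(i) and Theorem~\ref{thm:closed}, the minimum is attained
inside $K(k_1^*)$. On subfields of $K(k_1^*)$ the function $\delta$ is
unchanged, because $\Omega_{X_{k'^*}/X_{k_1^*}}$ is torsion-free by
Lemma~\ref{lem:flat}(i).
\end{proof}

\section{The fundamental lemma for polynomial maps}

We now study the projection of a basic set. We first show that it is open at
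generic points. If it contains no such point, it is small by the results of the
previous part. If it contains one, we reduce to a system with
finite-dimensional fibres and continue its solutions along the Berkovich disc.

\subsection{Lifting solutions}

\begin{df}
A \emph{chart} at a solution $(t,\lambda)$ of a system consists of a section
$x=(t,y)$ of a bundle $\cE=\cO(1)^N\oplus\cO(m)^{r+1}$ with $m\ge1$, and of a
column $\Phi$ and a matrix $\Psi$ of homogeneous polynomials in $(x,\lambda)$,
such that:
\begin{enumerate}
\item $\Phi$ includes the equations of the system, and $\Phi(x,\lambda)=0$;
\item $\Psi\Phi$ vanishes on the total space of $\cE\oplus\cF$;
\item at $(x,\lambda)$, the sequence
$\cE\xrightarrow{\partial\Phi/\partial x}\cE_1\xrightarrow{\Psi}\cE_2$ is exact,
and the kernel $\cN$ of the first map is spanned.
\end{enumerate}
Here $\cE_1$ and $\cE_2$ are the sums of line bundles in which $\Phi$ and
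$\Psi\Phi$ take their values.
\end{df}

Since $H^1(\cN)=0$, the sequence in (iii) remains exact on global sections.
Condition (iii) is insensitive to extension of~$k$.

\begin{prop}\label{prop:chart}
Let $P$ be $P(k')$ or $\bP(k')$. Let $(t,\lambda)$ be a solution in $P$ of a
system whose coefficients lie in a closed base~$L$. If $\lambda$ is generic
over $L$, there is a chart at $(t,\lambda)$ with coefficients in~$L$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:primes}(i), the prime factors of elements of $L^\times$ lie
in~$L$. Let $u,u'\in L$ be independent primes, and write $au+bu'=e_j^2$ with
$a,b\in P_1$. Then $\dd a/u'=-\dd b/u$ is a global section of $\Omega_L$, so
$a,b\in L$. Hence the rings $L\cap P[1/e_j]_0$, for $j=0,1$, are principal.
They glue to a Dedekind scheme $X_L$ with function field~$L$, and $\cF$ descends
to~$X_L$. The map $X\to X_L$ sends a closed point either to the generic point,
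or to a closed point with the same uniformizer.

Let $Y$ be the closure of the image of $X$ under $(t,\lambda)$ in the total
space of $\cO(1)^N\oplus\cF$ over~$X_L$. It is an excellent integral scheme of
characteristic zero, so it has a regular blow-up $\widetilde Y$~\cite{Tem}. Our
map lifts to $s:X\to\widetilde Y$ by properness.

The scheme $\widetilde Y$ is smooth over $X_L$ along~$s$. This is clear on the
generic fibre. At a closed point of $X_L$, a uniformizer remains a uniformizer
on~$X$. It is therefore not in the square of the maximal ideal of
$\widetilde Y$ at the image point, and the fibre is regular there.

The map $s^*\Omega_{\widetilde Y/X_L}\to\Omega_L$ is injective, since $s$ is
dominant. By Lemma~\ref{lem:generic}, the cokernel of
$\cF^\vee\hookrightarrow s^*\Omega_{\widetilde Y/X_L}$ is a bundle with slopes
$\le0$. So, along $s$, the scheme $\widetilde Y$ is smooth over the total space
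of $\cF$, with spanned relative tangent bundle.

Embed $\widetilde Y$ in $Y\times\mathbb P^r$. The map $X\to\mathbb P^r$ is given
by a tuple $y\in P_m^{r+1}$ without common zero. Taking a Segre product with
$(e_0:e_1)$, we may assume $m\ge1$. Let $\widehat Y$ be the cone over
$\widetilde Y$, a closed subscheme of the total space of $\cE\oplus\cF$. Away
from $y=0$ it is a $\mathbb G_m$-torsor over~$\widetilde Y$. So it is also
smooth over the total space of $\cF$ along $(x,\lambda)$. Its relative tangent
bundle $\cN$ is an extension of the previous one by $\cO$, hence is spanned.

Let $\Phi$ be generators of the ideal sheaf of $\widehat Y$ that include the
given equations, and let $\Psi$ generate their relations. Pulling back this
presentation and dualizing identifies $\ker\Psi(x,\lambda)$ with the normal
bundle. By smoothness, this is $\cE/\cN$.
\end{proof}

\begin{lem}\label{lem:newton}
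Let $V,V_1,V_2$ be Banach spaces. Let $\Phi_i:V\to V_1$ and
$\Psi_i:V\to\Hom(V_1,V_2)$ be continuous polynomial maps, with uniformly bounded
degrees and coefficients, such that $\Psi_i\Phi_i=0$. Let $\Phi,\Psi$ be the
induced maps on~$V^*$. Let $(x_i)$ be a bounded family such that
$\Phi(\bar x)=0$ and $\ker\Psi(\bar x)$ is the image of $\dd\Phi_{\bar x}$. Then
there is a family $(x_i')$ with the same limit such that $\Phi_i(x_i')=0$ for
most~$i$.
\end{lem}

\begin{proof}
Put $\epsilon_i=|\Phi_i(x_i)|^{1/2}$. This tends to zero, and we may assume it
is non-zero. Starting from $x_i$, replace $x$, for as long as possible, by a
point $x'$ with
\[
|\Phi_i(x')|\le|\Phi_i(x)|/2,\qquad|x'-x|\le|\Phi_i(x)|/\epsilon_i.
\]
All these points lie within $\epsilon_i$ of~$x_i$. If the process never stops,
it converges to a zero of~$\Phi_i$.

Suppose that for most $i$ it stops at a point $x'_i$, so that
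$\Phi_i(x'_i)\ne0$. Choose $c_i\in p^{\mathbb Z}$ with
$|c_i|\le|\Phi_i(x'_i)|<p|c_i|$. The limit of $\Phi_i(x'_i)/c_i$ lies in
$\ker\Psi(\bar x)$, so it equals $\dd\Phi_{\bar x}(\bar v)$ for a bounded family
$(v_i)$. Then $\Phi_i(x'_i-c_iv_i)/c_i$ tends to zero. Thus $x'_i-c_iv_i$ is an
allowed next step for most~$i$, a contradiction.
\end{proof}

\begin{prop}\label{prop:open}
\begin{enumerate}
\item Let $(t,\lambda)$ be a solution of a system over an extension of~$k$, with
$\lambda$ generic over $K(k)$. Then the projection from the set of types of
solutions to $\D^d$ is open at the type of $(t,\lambda)$.
\item For a basic set, a point of $F(k')$ lies in $A(k')$ if and only if its
type lies in~$\cA$.
\end{enumerate}
\end{prop}

\begin{proof}
In the situation of (i), let $\Theta$ be a neighbourhood of the type of
$(t,\lambda)$, and let $k''$ be any extension of~$k$. We claim that every
$\lambda'\in F(k'')$ whose type is near enough to that of $\lambda$ lifts to a
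solution over $k''$ with type in~$\Theta$.

Take a chart $x=(t,y)$ with coefficients in $K(k)$. Write the entries of $y$ as
products of elements of $U$, and let $u$ be the tuple of these factors. Suppose
that the claim fails. Projections of polydiscs are open, and classical points
over $k''$ are dense. So each neighbourhood $i$ of the type of $(t,u,\lambda)$
contains the type of a $k''$-point $(t^{(i)},u^{(i)},\lambda^{(i)})$ such that
$\lambda^{(i)}$ has no such lift.

Take an ultrafilter along which these neighbourhoods shrink. The limit has the
same type as $(t,u,\lambda)$, so it satisfies the conditions of a chart. By
Lemmas~\ref{lem:ultra} and~\ref{lem:newton}, we can change the corresponding
points $x^{(i)}$, keeping their limit, so that
$\Phi(x^{(i)},\lambda^{(i)})=0$. The types of the resulting solutions converge
to that of $(t,\lambda)$. Most of them thus lie in $\Theta$, a contradiction.

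Taking $k''$ large enough to realize all types gives~(i). For (ii), a point of
$F(k')$ with type in $\cA$ lifts over some extension of~$k'$. Substitute it in
the system and apply the claim over $k'$, with $d=0$ and $k''=k'$.
\end{proof}

\subsection{Small subsets}

From now on $d\ge1$. We call $S\subset F(k)$ \emph{small} if it is nowhere dense
and, in case $d=1$, has finite Assouad dimension. Finite unions of small sets
are small. A \emph{polydisc} is a closed polydisc in $\D^d$ with classical
centre and positive radii.

\begin{lem}\label{lem:zoom}
Suppose that $S\subset F(k)$ has infinite Assouad dimension. Then there are
$\lambda^\circ\in S^\cU$ and $\varepsilon\in\bQ^\times$ such that the limits of
the bounded elements $\mu=(\lambda-\lambda^\circ)/\varepsilon$, for
$\lambda\in S^\cU$, form a non-separable subset of $F(k^*)$.
\end{lem}

\begin{proof}
For each $i$, some ball of radius $r_i$ contains $2^i$ points of $S$ at mutual
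distances greater than $r_i/p$. Let $\lambda_i^\circ$ be one of them, and choose
$\varepsilon_i\in\Qp$ with $r_i\le|\varepsilon_i|<pr_i$. Label the points by the
binary words of length~$i$. Each infinite binary word then gives a limit, and
these limits are at mutual distances at least $p^{-2}$.
\end{proof}

\begin{prop}\label{prop:small}
Let $S\subset F(k)$, and let $R_0\subset\bK(k)$ be a base of finite
transcendence degree over~$\bQ$. If no element of $S^\cU$ is generic over $R_0$,
then $S$ is small.
\end{prop}

\begin{proof}
Take $R_1$ as in Corollary~\ref{cor:defect}. No element of $S^\cU$ is generic
over $R_1$, since spanned sheaves remain spanned under pull-back and passage to
torsion-free quotients.

Suppose that $S$ is dense in a ball. Then the limits of bounded elements
$\lambda\in S^\cU$ fill a ball of $F(k^*)$. The spaces $E_{1,h}(k^*)$ are not
separable. By Corollary~\ref{cor:sep}, we may therefore choose the components of
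$\bar\lambda$ one after another so that $\bar\lambda$ is generic
over~$\bar R_1$. Lemma~\ref{lem:Delta}(iii) gives the contradiction
\[
d=\Delta(\bar R_1(\bar\lambda))-\Delta(\bar R_1)
\le\Delta(R_1(\lambda))-\Delta(R_1)<d.
\]

Now let $d=1$. For $\lambda,\lambda^\circ\in S^\cU$, the field
$R=R_1(\lambda,\lambda^\circ)$ lies in $\cl(R_1)$. By
Lemma~\ref{lem:Delta}(ii) and the choice of $R_1$, we get
$\bar R\subset\cl(\bar R_1)$. So all the limits in Lemma~\ref{lem:zoom} lie in
$\cl(\bar R_1)$. They form a separable set by Corollary~\ref{cor:sep}, and $S$
has finite Assouad dimension.
\end{proof}

\begin{cor}\label{cor:small}
If the image $\cA$ of a basic set contains no Gauss point of a polydisc, then
$A(k)$ is small.
\end{cor}

\begin{proof}
Let $R_0$ be a finitely generated base containing the coefficients of the
system. If $A(k)$ is not small, there is a solution in $\bP(k)$ with $g\ne0$ and
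$\lambda$ generic over $\cl(R_0)$. It has a chart by
Proposition~\ref{prop:chart}. By \L o\'s's theorem, some solution $(t,\lambda)$
over $k$ with $g\ne0$ has a chart.

In an extension of $k$, choose points $\lambda^{(i)}$ that realize the Gauss
points of polydiscs shrinking to~$\lambda$. Then $\lambda^{(i)}\to\lambda$. By
Lemma~\ref{lem:newton}, most $\lambda^{(i)}$ lift to solutions with $g\ne0$.
This contradicts the hypothesis.
\end{proof}

\subsection{Continuation in dimension one}

In this subsection $d=1$.

\begin{df}
Given a system, let $Z$ be the set of types of the solutions for which
$t_1,\dots,t_N$ are linearly independent over~$\Qp$. We call $Z$ a \emph{rigid
set} if, at each such solution, the kernel of the Jacobian matrix with respect
to $t$ is a bundle with slopes $\le0$.
\end{df}

\begin{prop}\label{prop:rigid}
Suppose that the image $\cA$ of a basic set contains a non-classical point.
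After an extension of $k$, there is a rigid set whose image in $\D$ lies in
$\cA$ and contains a non-classical point.
\end{prop}

\begin{proof}
\emph{Step (i): cutting down the fibres.} Take a solution $(t,\lambda)$ with
$g\ne0$ and $\lambda$ non-classical, and a chart $(x,\Phi,\Psi)$ at it. Extend
$k$ so that $(x,\lambda)$ becomes a $k$-point. Choose a trivial subsheaf
$\cN_0\subset\cN$ of full rank. Since $\cN$ is a subbundle of $\cE$, the map
from $\cN$ onto the torsion sheaf $\cN/\cN_0$ extends to~$\cE$. Let $\cE'$ be
the kernel of the extension. Then $0\to\cN_0\to\cE'\to\cE_1\to\cE_2$ is exact.

Over a further extension, choose non-classical points tending to~$\lambda$.
Lemma~\ref{lem:newton}, applied on $x+H^0(\cE')$, gives solutions
$(x',\lambda')$ of $\Phi=0$ arbitrarily close to $(x,\lambda)$, with $g\ne0$ and
$\lambda'$ non-classical. At $(x,\lambda)$, the operator
$\partial\Phi/\partial x$ is bounded below on a closed subspace of finite
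codimension in $H^0(\cE')$. The same holds at $(x',\lambda')$ if this point is
close enough. So the kernel $\cN'$ of $\cE'\to\cE_1$ at $(x',\lambda')$ has
slopes $\le0$.

Put $L=K(k)$. Differentiating the equations shows that $\dd x'$ is a section of
$\cN'\otimes\Omega_{L(\lambda')}$. Hence $\cW_{L(\lambda',x')/L(\lambda')}$ is
spanned. By Lemma~\ref{lem:primes}(ii), there is a family of primes
$s=(s_1,\dots,s_l)$ such that $\cW_s\subset\Omega_{L(\lambda')}$ is spanned. We
may assume that it contains $e_0$, $e_1$ and the non-zero entries of $t'$, where
$x'=(t',y')$. By Lemma~\ref{lem:generic}, $\Omega_{L(\lambda')}$ is the cokernel
of $\dd\lambda'$, and $\cW_s$ has slopes $\le0$. So $\cW_s\simeq\cO^n$ for
some~$n$.

\emph{Step (ii): forcing the same property at every solution.} Let $\Phi'$ be
homogeneous polynomials generating the relations of $(s,\lambda')$ over $L$, and
including the original equations. Put $J=\partial\Phi'/\partial s$. At
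$(s,\lambda')$, its kernel is $\cW_s^\vee\simeq\cO^n$. Let $b$ be an $l\times n$
matrix over $U$ whose columns trivialize this kernel.

Consider the following polynomials $G$ in $(s,b,\lambda)$: the polynomial $g$,
the entries of $s$, the non-zero entries and non-zero maximal minors of~$b$, and
one non-zero minor of $J$ of size $l-n$. Here ``non-zero'' refers to our point.
Let $t$ now denote a basis of the $\Qp$-span of the prime factors of their
values. Each value has the form $c\prod\ell(t)$, with $c\in\Qp^\times$ and
non-zero linear forms $\ell$ over~$\Qp$. These forms span the dual space. In
particular, $s$ and $b$ are linear in~$t$. Our new system in $(t,\lambda)$ is
\[
\Phi'(s,\lambda)=0,\qquad Jb=0,\qquad
G(s,b,\lambda)=c\prod\ell(t)\quad\text{for each }G.
\]

Take any solution with $t$ independent. All the $G$ are non-zero there, so the
type of $\lambda$ lies in~$\cA$. Two primes $\ell(t)$ are proportional only if
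the forms are, so the maximal minors of $b$ still have no common zero. As $J$
has rank at least $l-n$, the matrix $b$ still trivializes $\ker J$.

Let $\dot t$ solve the linearized system, with $\lambda$ fixed. Then
$J\dot s=0$, so $\dot s$ lies in a finite-dimensional $\Qp$-vector space. If
$\dot s=0$, the same holds for~$\dot b$. If both vanish, then
$\sum\ell(\dot t)/\ell(t)=0$ for each~$G$. Looking at poles, we get
$\ell(\dot t)\in\Qp\,\ell(t)$ for every~$\ell$. So the solutions $\dot t$ form a
finite-dimensional space, and the system defines a rigid set.
\end{proof}

\begin{lem}\label{lem:limit}
Let $Z$ be rigid. Let $R_1\subset\bK(k_1)$ be a base with the property of
Corollary~\ref{cor:defect}, containing the coefficients of the system. Let
$(t,\lambda)$ be the class of a sequence of solutions over an extension of
$k_1$, with types in~$Z$. Let $\mu$ be a bounded section of $\cF$ with
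$R_1(\mu)=R_1(\lambda)$ and $\bar\mu\notin\cl(\bar R_1)$. Then
$\bar u\in\cl(\bar R_1(\bar\mu))$ for every bounded $\bQ$-linear combination $u$
of the~$t_j$.
\end{lem}

\begin{proof}
The kernel $\cN$ of the Jacobian matrix has slopes $\le0$ on~$\bX$, and $\dd t$
is a section of $\cN\otimes\Omega_{R_1(\lambda)}$. So $R=R_1(\mu,t)$ lies in
$\cl(R_1(\mu))$, and $\Delta(R)\le\Delta(R_1)+1$. Hence
$\Delta(\bar R)\le\Delta(\bar R_1)+1=\Delta(\bar R_1(\bar\mu))$. We conclude by
Lemma~\ref{lem:Delta}(ii).
\end{proof}

We measure the degeneration of a point $z\in Z$ by
\[
\psi(z)=\max_q\bigl|\log|q\cdot t(z)|\bigr|,
\qquad q\in\mathbb Z_p^N\setminus p\mathbb Z_p^N .
\]
Near a given point of $Z$, the norm $|q\cdot t|$ depends only on $q$ modulo a
fixed power of~$p$. So $Z$ is open in the set of types of solutions, and $\psi$
is locally a finite maximum. The points of $Z$ that lie above a compact subset
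of $\D$ and satisfy $\psi\le c$ form a compact set.

A \emph{segment} in $\D$ is a path $(\zeta(r))_{r_0\le r\le r_1}$ with
$0<r_0\le r_1<1$. Here $\zeta(r_0)$ is a point of radius $r_0$, and $\zeta(r)$
is the point of radius $r$ above it in the tree~$\D$. For a non-zero polynomial
$a\in k[T]$, the function $\log|a(\zeta(r))|$ of $\log r$ has slopes in
$[0,\deg a]$. Any two non-classical points are joined by two segments.

\begin{lem}\label{lem:continue}
Let $Z$ be rigid, let $Z_\Sigma$ be its part above a segment $\Sigma$, and let
$D\ge0$. Suppose that, for each $z\in Z_\Sigma$ and each non-zero
$q\in\Qp^N$, we have
\begin{equation}\label{eq:lip}
\bigl|\log|q\cdot t(z')|-\log|q\cdot t(z)|\bigr|\le D\,|\log r(z')-\log r(z)|
\end{equation}
for all $z'\in Z_\Sigma$ near~$z$. If $z\in Z_\Sigma$, then every point
$\zeta(r)$ of $\Sigma$ has a preimage $z'$ with
$\psi(z')\le\psi(z)+D|\log r-\log r(z)|$.
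\end{lem}

\begin{proof}
The set of radii $r$ with this property contains $r(z)$, and it is closed by
compactness. Let $r$ belong to it, with preimage~$z'$. By
Proposition~\ref{prop:open}(i), all radii near $r$ have preimages near $z'$,
where the bound~\eqref{eq:lip} applies to~$\psi$. So the set contains all radii
near $r$ that are further from $r(z)$. It is therefore the whole interval.
\end{proof}

\begin{prop}\label{prop:dimone}
If the image $\cA$ of a basic set contains one non-classical point, it contains
all of them, and $F(k)\setminus A(k)$ has finite Assouad dimension.
\end{prop}

\begin{proof}
A non-classical point has a non-classical lift to any extension. By
Proposition~\ref{prop:open}(ii), both conclusions may therefore be checked after
extending~$k$. So we may use the rigid set $Z$ of Proposition~\ref{prop:rigid}.

\emph{Step (i): every non-classical point is in the image of~$Z$.} Choose $R_1$
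as in Lemma~\ref{lem:limit}, and replace $k$ by~$k_1$. Then
$\bar R_1\subset K(k^*)$. By Lemma~\ref{lem:continue}, it suffices to
prove~\eqref{eq:lip} on each segment $\Sigma$, for some~$D$.

Otherwise, for each $i$ the hypothesis of that lemma fails with $D=i$ at some
pair $(z_i,q_i)$. Realize the $z_i$ by solutions $(t^{(i)},\lambda^{(i)})$ in
one extension. Scale $q_i$ so that $u_i=q_i\cdot t^{(i)}$ has norm in $[1,p)$.
Put $T_i=T(\lambda^{(i)})$ and $S_i=T(u_i)$. The $T_i$ are at distance at least
$r_0$ from~$k$, so $\bar T\notin k^*$.

Apply Lemma~\ref{lem:limit} with $\mu=\lambda$, and Theorem~\ref{thm:closed}.
They show that $\bar S$ lies in the completed algebraic closure of
$k^*(\bar T)$. As $\bar S\ne0$, some $\alpha$ algebraic over $k^*(\bar T)$
satisfies $|\bar S-\alpha|<|\bar S|$. An equation
$\sum a_j(\bar T)\alpha^j=0$, with $a_j\in k^*[T]$ not all zero, then gives
\[
\Bigl|\sum a_j(\bar T)\bar S^j\Bigr|<\max_j|a_j(\bar T)\bar S^j| .
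\]
Lift the $a_j$ to polynomials $a_{j,i}\in k[T]$, of degree at most
$n=\max\deg a_j$. For most $i$, the same strict inequality holds at~$z_i$. It
then holds near $z_i$ for the functions $T(\lambda)$ and $S=T(q_i\cdot t)$.

At each such point, two terms of the sum have the same non-zero absolute value.
So on $Z_\Sigma$ near $z_i$, the value of $\log|S|$ is given by one of the
finitely many functions
\[
\frac{\log|a_{j,i}(\zeta(r))|-\log|a_{l,i}(\zeta(r))|}{l-j}.
\]
These are $n$-Lipschitz in $\log r$. By continuity, only those that agree with
$\log|S|$ at $z_i$ occur near~$z_i$. Finally,
$\log|q_i\cdot t|=\max_m(m\log p+p^m\log|S|)$, and $|S_i|$ stays in a compact
subset of $(0,1)$. So \eqref{eq:lip} holds at $(z_i,q_i)$ for most $i$, with a
constant independent of~$i$. This is a contradiction.

\emph{Step (ii): the exceptional set.} Suppose that $F(k)\setminus A(k)$ has
infinite Assouad dimension. Take $\lambda^\circ$ and $\varepsilon$ as in
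Lemma~\ref{lem:zoom}. Choose $R_1\subset\bK(k_1)$ as in Lemma~\ref{lem:limit},
now also containing~$\lambda^\circ$. By Corollary~\ref{cor:sep}, there is a
sequence $\lambda=(\lambda^{(i)})$ in $F(k)\setminus A(k)$ such that
$\mu=(\lambda-\lambda^\circ)/\varepsilon$ is bounded and
$\bar\mu\notin\cl(\bar R_1)$. From now on we consider $Z$ and $\D$ over~$k_1$.

We claim that, for most $i$, all the functions $|q\cdot t|$ are locally constant
on the part of $Z$ above some open disc around $\lambda^{(i)}$. If not, for most
$i$ we can choose a solution $(t'^{(i)},\lambda'^{(i)})$ with type $z_i\in Z$,
and a vector $q_i$, such that $|q_i\cdot t|$ is not locally constant at $z_i$
and
\[
|\lambda'^{(i)}-\lambda^{(i)}|\le|\varepsilon_i|/i.
\]
Scale $u_i=q_i\cdot t'^{(i)}$ to have norm in $[1,p)$. The element
$(\lambda'-\lambda^\circ)/\varepsilon$ has the same limit $\bar\mu$ as~$\mu$. By
Lemma~\ref{lem:limit} and Theorem~\ref{thm:closed},
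\[
\bar u\in\cl(\bar R_1(\bar\mu))\subset K(k_1^*).
\]
So for most $i$ there is $v_i\in U(k_1)$ with $|u_i-v_i|<|v_i|$. This is an open
condition on $z_i$, and it forces $|q_i\cdot t|=|v_i|$ nearby. This proves the
claim.

Fix such an $i$ and such a disc. Step~(i), applied over $k_1$, gives a point
$z\in Z$ above the Gauss point of a smaller disc centred at $\lambda^{(i)}$.
Apply Lemma~\ref{lem:continue} with $D=0$. The Gauss points of all still smaller
discs with this centre have preimages with $\psi\le\psi(z)$. By compactness, so
does $\lambda^{(i)}$ itself. Proposition~\ref{prop:open}(ii) gives
$\lambda^{(i)}\in A(k)$, a contradiction.
\end{proof}

\subsection{Images and fibres}

\begin{thm}\label{thm:main}
Let $f:E\to E'$ be a polynomial map of Banach-Colmez spaces, with $E'$ connected
and non-zero. Let $M\subset E$ be constructible. Then exactly one of the sets
$f(M)$ and $E'\setminus f(M)$ is nowhere dense. If $E'$ has dimension one, this
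set has finite Assouad dimension.
\end{thm}

\begin{proof}
The two sets cannot both be nowhere dense. By Lemma~\ref{lem:cover}, we have
$E'=F/V$ with $V$ finite-dimensional, so $F\simeq E'\times V$ as Banach spaces.
By Proposition~\ref{prop:reduce}, it suffices to show, for each basic set, that
$A(k)$ or its complement is small. By Corollary~\ref{cor:small}, we may assume
that $\cA$ contains the Gauss point of a polydisc.

Whenever $\cA$ contains the Gauss point of a polydisc $\Pi$, it contains a
neighbourhood of that point, by Proposition~\ref{prop:open}(i). It then contains
a polydisc inside~$\Pi$. So let $\prod D_l\subset\cA$ be a polydisc. Fix $j$,
and let $D_j'\subset\D$ be any closed disc.

Choose $(\lambda_l)_{l\ne j}$, over an extension $k'$, realizing the Gauss point
of $\prod_{l\ne j}D_l$. Substituting these values gives a basic set over $k'$
with $d=1$, whose image contains the Gauss point of~$D_j$. By
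Proposition~\ref{prop:dimone}, it contains the Gauss point of~$D_j'$. Hence
$\cA$ contains the Gauss point of $D_j'\times\prod_{l\ne j}D_l$, and so a
polydisc inside this product.

Changing the factors one at a time, we see that every polydisc contains a
polydisc that lies in~$\cA$. By Proposition~\ref{prop:open}(ii), the complement
of $A(k)$ is nowhere dense. If $d=1$, it has finite Assouad dimension by
Proposition~\ref{prop:dimone}.
\end{proof}

The derivative $\dd f_x$ of a polynomial map is a morphism of Banach-Colmez
spaces. A \emph{critical value} is the image of a point $x$ at which $\dd f_x$
is not surjective.

\begin{thm}\label{thm:fibres}
Let $f:E\to E'$ be polynomial, with $E'$ connected and non-zero.
\begin{enumerate}
\item The set of critical values is nowhere dense. If $\dim E'=1$, it has finite
Assouad dimension.
\item Every other fibre is a $\Qp$-analytic Banach manifold. Its tangent spaces
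are Banach-Colmez spaces of dimension $\dim E-\dim E'$ and height
$\haut E-\haut E'$.
\item The image $f(E)$ contains a dense open set if and only if some $\dd f_x$
is surjective.
\item If $E'=C$, then either $f$ factors through $\pi_0(E)$, or $f$ is
surjective.
\end{enumerate}
\end{thm}

\begin{proof}
(i) Write $E'=F/V$. We may assume $E=H^0(\cE)$, and describe the graph of $f$
by~\eqref{eq:graph}, with $u=\lambda$. Let $R_0$ be a finitely generated base
over which these equations and bundles are defined. Let $S\subset F(k)$ be the
inverse image of the set of critical values. An element $\lambda\in S^\cU$ comes
from a solution $(x,\kappa,\lambda)$ in $\bP(k)$ such that no $\dd f_{x_i}$ is
surjective.

Suppose that $\lambda$ is generic over $L=\cl(R_0)$. Let $\cW\subset\Omega_L$ be
generated by $\dd x$, $\dd\kappa$ and $\dd\lambda$. By Lemma~\ref{lem:generic},
$\cW/\cF^\vee$ is a bundle with spanned dual. So every
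$\dot\lambda\in F(k)^\cU=\Hom(\cF^\vee,\cO)$ extends to a map $\cW\to\cO$.
Applying this map to the differential of~\eqref{eq:graph}, we obtain $\dot x$
and $\dot\kappa$ with $\alpha(\dot\kappa)=\dd\nu_x(\dot x)$ and
$\alpha'(\dot\kappa)=\dot\lambda$. Thus $\dot\lambda$ represents
$\dd f_x(\dot x)$. This is absurd if the class of each $\dot\lambda_i$ is chosen
outside the image of $\dd f_{x_i}$. Hence $S$ is small, by
Proposition~\ref{prop:small}.

(ii) As in~\cite{HL}, this follows from the analytic implicit function theorem,
since closed subspaces of $\Qp$-Banach spaces are complemented. The tangent
space is $\ker\dd f_x$, and dimension and height are additive.

(iii) If some $\dd f_x$ is surjective, then $f(E)$ has an interior point, and we
apply Theorem~\ref{thm:main}. Otherwise all values are critical, and we
apply~(i).

(iv) Suppose that $f$ is not constant on some coset of~$E^0$. By
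Lemma~\ref{lem:cover}, its composite with some affine map $E_{1,h}\to E$ is not
constant. So we may assume $E=E_{1,h}$, which is the perfectoid open unit disc
over $C$~\cite[II.2]{FS}.

Let $c\in C$, and suppose that $f-c$ has no zero over any extension. Then it is
a unit on each closed subdisc. A unit of $C\langle T^{1/p^\infty}\rangle$ has
constant absolute value, because after normalization its reduction is a
non-zero constant. So $f$ is bounded on~$E$. It is a polynomial on each
$\Qp$-line through the origin, hence constant, a contradiction. Thus $c$ is a
value of $f$ over some extension. It is a value over $C$ by
Propositions~\ref{prop:reduce} and~\ref{prop:open}(ii).
\end{proof}

In particular, let $E$ be an extension of $C$ by a $\Qp$-vector space of
dimension~$h$, and let $f:E\to C$ be polynomial. Either $f$ factors through
$\pi_0(E)$, which has dimension at most~$h$; or $f$ is onto, and its fibres
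outside a set of finite Assouad dimension are $\Qp$-analytic manifolds of
dimension~$h$. For linear $f$, this is~\cite[Theorem 2.4.1]{Plut}.

Theorem~\ref{thm:main} also shows when the intersections studied in~\cite{HL}
are non-empty, for general translates of an algebraic variety.

\begin{cor}
Let $\iota:E\to C^n$ be a morphism of Banach-Colmez spaces, and let
$W\subset C^n$ be a locally closed algebraic subvariety. Suppose that
$T_wW+\iota(E)=C^n$ at one smooth point $w$ of~$W$. Then $W+a$ meets $\iota(E)$
for all $a$ in a dense open subset of~$C^n$.
\end{cor}

\begin{proof}
Apply Theorem~\ref{thm:main} to the map $(x,v)\mapsto\iota(x)-v$ on $E\times W$.
Its image has an interior point by the implicit function theorem.
\end{proof}

\begin{exs}\label{ex:sharp}
The following examples mark the limits of these results.
\begin{enumerate}
\item ``Polynomial'' cannot be replaced by ``analytic''. The untilted coordinate
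$x\mapsto T(x)^\sharp$ is an analytic function $U\to C$ whose image is the open
unit disc.
\item The target must be connected, as the map $x\mapsto x^2$ on $\Qp$ shows.
\item Any finite-dimensional $\Qp$-subspace $V\subset C$ is the zero set of
$C\to C/V$. So both $V$ and $C\setminus V$ are constructible. In either case of
Theorem~\ref{thm:main}, the exceptional set can thus have arbitrarily large
dimension, even for $E=E'=C$.
\item Theorem~\ref{thm:fibres}(iv) does not extend to $E'=C^2$, as the map
$(x,y)\mapsto(x,xy)$ shows.
\end{enumerate}
\end{exs}

\begin{thebibliography}{Stacks}
\bibitem[AL21]{AL} J.~Ansch\"utz and A.-C.~Le~Bras, \emph{A Fourier transform
for Banach-Colmez spaces}, arXiv:2111.11116.
\bibitem[BY15]{BY} I.~Ben~Yaacov, \emph{Tensor products of valued fields}, Bull.
London Math. Soc. 47 (2015); arXiv:1302.1381.
\bibitem[Ber90]{Ber90} V.~Berkovich, \emph{Spectral theory and analytic geometry
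over non-Archimedean fields}, Math. Surveys Monogr. 33, Amer. Math. Soc., 1990.
\bibitem[Ber93]{Ber93} V.~Berkovich, \emph{\'Etale cohomology for
non-Archimedean analytic spaces}, Publ. Math. IH\'ES 78 (1993).
\bibitem[BM16]{BM} F.~Bogomolov and M.~McQuillan, \emph{Rational curves on
foliated varieties}, in Foliation theory in algebraic geometry, Springer, 2016.
\bibitem[Bos01]{Bost} J.-B.~Bost, \emph{Algebraic leaves of algebraic foliations
over number fields}, Publ. Math. IH\'ES 93 (2001).
\bibitem[Col02]{Col} P.~Colmez, \emph{Espaces de Banach de dimension finie},
J.~Inst. Math. Jussieu 1 (2002).
\bibitem[CF00]{CF} P.~Colmez and J.-M.~Fontaine, \emph{Construction des
repr\'esentations $p$-adiques semi-stables}, Invent. Math. 140 (2000).
\bibitem[DJL26]{DJL} H.~Du, Q.~Jiang and Y.~Liu, \emph{Modular variants of
$p$-adic fundamental sequence}, arXiv:2606.12220.
\bibitem[FF18]{FF} L.~Fargues and J.-M.~Fontaine, \emph{Courbes et fibr\'es
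vectoriels en th\'eorie de Hodge $p$-adique}, Ast\'erisque 406 (2018).
\bibitem[FS21]{FS} L.~Fargues and P.~Scholze, \emph{Geometrization of the local
Langlands correspondence}, arXiv:2102.13459.
\bibitem[GR03]{GR} O.~Gabber and L.~Ramero, \emph{Almost ring theory}, Lecture
Notes in Math. 1800, Springer, 2003.
\bibitem[HL26]{HL} S.~Howe and R.~Li, \emph{$\mathbb Q_p$-analytic intersections
of $\mathbb C_p$-analytic manifolds with perfectoid Banach--Colmez spaces},
arXiv:2611.31104.
\bibitem[Hru93]{Hru} E.~Hrushovski, \emph{A new strongly minimal set}, Ann. Pure
Appl. Logic 62 (1993).
\bibitem[LB18]{LB} A.-C.~Le~Bras, \emph{Espaces de Banach-Colmez et faisceaux
coh\'erents sur la courbe de Fargues-Fontaine}, Duke Math. J. 167 (2018).
\bibitem[Pl\^u16]{Plut} J.~Pl\^ut, \emph{Analytic $p$-adic Banach spaces and the
fundamental lemma of Colmez and Fontaine}, arXiv preprint, 2016.
\bibitem[Stacks]{Stacks} The Stacks Project Authors, \emph{The Stacks Project}.
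\bibitem[Tem08]{Tem} M.~Temkin, \emph{Desingularization of quasi-excellent
schemes in characteristic zero}, Adv. Math. 219 (2008).
\end{thebibliography}

\end{document}
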